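\documentclass[english]{amsart}
\usepackage{amsmath,amssymb,amsfonts,babel}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ep}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\newcommand{\dbar}{\bar\partial}
\newcommand{\dist}{\mathrm{dist}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemme}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem{remark}[thm]{Remark}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\title{The locus of entire curves on a surface of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction and main results}

\noindent One of the main uses of positivity in complex geometry is to decide when the leaves of a foliation are algebraic. Campana, Cao and P\u aun \cite{CCP} study this problem for stable foliations with vanishing first Chern class. They ask what their methods give when this class is negative, and they point to positivity along currents of bidimension $(1,1)$ as a further direction (Question 3.5 and Remark 5.3 there). The central open problem involving both themes is the Green--Griffiths--Lang conjecture, which is the subject of this article. We state the application first.
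\smallskip

\noindent An \emph{entire curve} in a projective manifold $X$ is a non-constant holomorphic map $\CC\to X$. The conjecture \cite{GG}, \cite{Lang} predicts that if $X$ is of general type, then a proper algebraic subset contains the images of all entire curves. For a surface, the union of these images should thus have real dimension at most two. We prove that it does.

\begin{thm}\label{surf}
Let $X$ be a smooth projective surface of general type. Then the union of all entire curves in $X$ has Hausdorff dimension at most two. In particular, almost every point of $X$ lies on no entire curve.
\end{thm}

\noindent The bound is attained as soon as there is one entire curve. The theorem also characterizes surfaces of general type.

\begin{cor}\label{dich}
A smooth projective surface is of general type if and only if the union of its entire curves has Lebesgue measure zero.
\end{cor}

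\noindent Algebraic degeneracy of entire curves is known under additional hypotheses. These include surfaces with $c_1^2>c_2$ (McQuillan \cite{McQ}, after Bogomolov \cite{Bog}), finite covers of abelian varieties \cite{NWY}, and generic hypersurfaces of large degree (see \cite{DEG}, \cite{Bro}, and the recent preprint \cite{K} on Kobayashi's conjecture). For an arbitrary $X$ of general type, Kobayashi and Ochiai \cite{KO} exclude dominant \emph{holomorphic families} of entire curves. To our knowledge, it was not known whether such a surface could have an entire curve through every point. Jet differentials alone do not settle this, since their base locus may dominate $X$, cf. \cite{DR}.
\smallskip

\noindent Theorem \ref{surf} follows from a result valid in every dimension. We call an entire curve $f$ \emph{differentially algebraic} if the following holds. Whenever $x,y$ are rational functions on $X$ which restrict to meromorphic functions along $f$, with $x$ non-constant there, some non-zero complex polynomial $F$ satisfies
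\begin{equation}\label{ode}
F\Big(x,y,\frac{dy}{dx},\dots,\frac{d^ky}{dx^k}\Big)=0\qquad\text{along } f.
\end{equation}

\begin{thm}\label{main}
Let $X$ be a projective manifold of general type and dimension $n\geq 2$. Then the union of all differentially algebraic entire curves in $X$ has Hausdorff dimension at most $2n-2$.
\end{thm}

\noindent No assumption is made on the order or the singularities of \eqref{ode}, nor on the growth of $f$.
\smallskip

\noindent The new ingredient is the following statement of Sard type. The complexity of a semi-algebraic set is defined in Section 2, and $e_1,\dots,e_n$ is the standard basis of $\CC^n$.

\begin{thm}\label{sard}
Fix $n,N'\geq1$ and a smooth affine variety $V\subset\CC^N$. There is a constant $C$ with the following property. Let $D\geq 2$ and $L\geq 1$, and let $G_1,\dots,G_D$ be polynomials of degree at most $D$ in $(t,\xi,\zeta)\in\CC^n\times\CC^{N'}\times\CC^N$. Then there is a semi-algebraic set $\Gamma\subset\CC^n$, of real dimension at most $2n-2$ and complexity at most $D^C$, such that the following holds whenever $\dist(t,\Gamma)>D^C/L$.

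For every $\xi$ and every $k\leq n$ there is $v\in\CC^{N'}$ such that every $\zeta\in V$ has a tangent vector $u\in T_\zeta V$ with
\begin{equation}\label{vel}
\big|dG_a(e_k,v,u)\big|\leq L\,\big|G_a(t,\xi,\zeta)\big|,\qquad a=1,\dots,D.
\end{equation}
\end{thm}

\begin{remark}{\rm
Think of $\xi$ as parametrizing subvarieties of $V$. The theorem says that, for $t$ outside a thin set, \emph{every} member of the family through $t$ can be moved in the direction $e_k$ with bounded speed at \emph{all} its points. It belongs to the tradition of Yomdin's quantitative Sard theorem \cite{YC}. Differentiating along a curve of worst points is an idea found in Kurdyka's work \cite{Kur}, and \eqref{vel} resembles the estimates of Lipschitz equisingularity \cite{Mos}. The use of auxiliary polynomials along a leaf is as in \cite{Bost}, \cite{BM}.}
\end{remark}

\begin{remark}{\rm
We do not prove the Green--Griffiths--Lang conjecture itself. Our exceptional set is not shown to be closed, and a Zariski dense entire curve is not excluded. The results of \cite{CCP} are not used in the proofs.}
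\end{remark}

\noindent {\bf Organization of the paper.} Section 2 collects standard tools. In Section 3 we deduce Theorem \ref{surf} from Theorem \ref{main}, prove Theorem \ref{sard} and construct the exceptional set. Section 4 shows that this set contains the curves. Section 5 contains the corollaries and some comments.

The idea is as follows. A disc of characteristic $m$ in a solution of \eqref{ode} is extremely close to an algebraic curve of degree $e^{o(m)}$. This curve depends algebraically on the initial conditions, hence on a \emph{bounded} number of parameters. If the center of the disc avoids a thin set, Theorem \ref{sard} gives normal fields along the disc which are almost holomorphic, have size $e^{o(m)}$, and are of unit size near the center. On the other hand $K_X$ is big, so subharmonicity forces their determinant to be exponentially small at the center.

\section{Semi-algebraic sets and meromorphic functions}

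\subsection{Semi-algebraic sets}
A semi-algebraic set has \emph{complexity} at most $B\geq2$ if it is a Boolean combination of sign conditions on at most $B$ real polynomials of degree at most $B$. The complexity of a map is that of its graph. We use two known facts.
\smallskip

\noindent (S1) Suppose that a set is defined by a first order formula in at most $p$ real variables, free or bound, involving at most $B$ polynomials of degree at most $B$. Then it has complexity at most $B^{C(p)}$, cf. \cite[Chapters 11, 14]{BPR}. This applies to derivatives of semi-algebraic maps. It also applies to choice functions, since a point of a non-empty semi-algebraic set can be selected by a formula, one coordinate at a time.
\smallskip

\noindent (S2) If $\Gamma\subset\R^p$ has dimension at most $k$ and complexity at most $B$, then its intersection with a unit ball is covered by $B^{C(p)}\delta^{-k}$ balls of radius $\delta$, for any $0<\delta\leq1$, cf. \cite[Chapter 5]{YC}.

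\begin{lemme}\label{logd}
Let $b$ be a real function of one real variable, semi-algebraic of complexity at most $B$. The set where $|b'|>L|b|$ has measure at most $B^C/L$, where $C$ is absolute.
\end{lemme}

\begin{proof}
The graph of $b$ lies in a plane algebraic curve of degree $e\leq B^2$. Away from finitely many points, $b$ is locally a branch of one of its components, and we may ignore the constant branches. Let $S\subset\CC$ be the set of zeros, poles and branch points of the other branches. It has $O(e^2)$ elements.

If $\dist(s,S)=\rho$, the branch at $s$ extends to the disc of center $s$ and radius $\rho$. There it has no zero and takes each value at most $e$ times. Hence the image of $\log b$ contains no disc of radius larger than $\pi e$. Bloch's theorem gives $|b'(s)/b(s)|\leq Ce/\rho$, and the lemma follows.
\end{proof}

\subsection{Meromorphic functions}
We write $\D_\rho=\{|z|<\rho\}$. We denote by $\mathfrak m(\rho,h)$ the mean of $\log^+|h|$ on $\partial\D_\rho$, and by $T(\rho,h)$ the Nevanlinna characteristic. Let $h$ be meromorphic near $\ol\D_{\rho'}$, with $h(0)\neq0,\infty$, and let $1\leq\rho<\rho'\leq 2$.
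\smallskip

\noindent (N1) On $\D_{\rho'}$ we can write $h=p/q$, where $p,q$ are holomorphic, bounded by $1$, without common zeros, and $|q(0)|=e^{-T(\rho',h)}$. By Jensen's formula, $T(\rho,h)+\log|q(0)|$ is the mean of $\log\max(|p|,|q|)$ on $\partial\D_\rho$.
\smallskip

\noindent (N2) The lemma on the logarithmic derivative \cite[Lemma 2.3]{Hay} gives
$$\mathfrak m(\rho,h'/h)\leq C\Big(1+\log^+T(\rho',h)+\log^+\frac1{\rho'-\rho}+\log^+\log^+\frac1{|h(0)|}\Big).$$

\noindent (N3) Cartan's lemma \cite[Lecture 11]{Lev}: let $\nu$ be a finite positive measure with compact support, and let $\delta>0$. Then $\int\log|z-\zeta|\,d\nu(\zeta)\geq\nu(\CC)\log(\delta/e)$ outside discs whose radii have sum at most $5\delta$.

\begin{lemme}\label{PJ}
Let $h$ be holomorphic and bounded by $1$ on $\D_{\rho+2\delta}$, where $1\leq\rho\leq2$ and $0<\delta\leq 1$. Assume that $|h(z_0)|\geq e^{-J}$ for some $|z_0|\leq1/2$ and $J\geq 1$. Then $h$ has at most $CJ/\delta$ zeros $a$ in $\D_{\rho+\delta}$, and on $\ol\D_\rho$ we have
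$$\log|h|\geq\sum_a\log|z-a|-CJ\delta^{-2},\qquad \Big|\frac{h'}h\Big|\leq\sum_a\frac1{|z-a|}+CJ\delta^{-2}.$$
\end{lemme}

\begin{proof}
The number of zeros is bounded by Jensen's formula. Divide $h$ by the Blaschke product of $\D_{\rho+2\delta}$ with these zeros. Then apply Harnack's inequality on $\D_{\rho+\delta}$ to the logarithm of the modulus of the quotient.
\end{proof}

\section{Proof of the main result: the algebraic part}

\subsection{Theorem \ref{main} implies Theorem \ref{surf}}
We show that every entire curve $f$ in a surface of general type is differentially algebraic. If $f$ is not Zariski dense, or if $x,y$ are algebraically dependent, then \eqref{ode} holds with $k=0$. We assume that neither is the case.

There is a non-zero Green--Griffiths jet differential $P$ on $X$, of some order $k$, with values in the dual of an ample line bundle \cite{GG}, \cite{Dem11}. It vanishes on the jets of all entire curves \cite{SY}, \cite{Dem97}. On a Zariski open set of the jet space we use the fiber coordinates $x',\dots,x^{(k)}$ and $dy/dx,\dots,d^ky/dx^k$, and we expand
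$$P=\sum_\alpha P_\alpha\Big(\frac{dy}{dx},\dots,\frac{d^ky}{dx^k}\Big)(x')^{\alpha_1}\cdots(x^{(k)})^{\alpha_k}.$$
The $P_\alpha$ are polynomials over $\CC(X)$, not all zero.

Replace $f$ by $f\circ h$, where $h$ is a polynomial. At a general point of $f$ this changes $x',\dots,x^{(k)}$ arbitrarily and leaves the $d^jy/dx^j$ unchanged. Hence every $P_\alpha$ vanishes along $f$. Since $\CC(X)$ is algebraic over $\CC(x,y)$, we obtain \eqref{ode}.

\subsection{Proof of Theorem \ref{sard}}
Fix $k$. Call $(t,\xi)$ \emph{bad} if no $v$ as in the statement exists, and call $t$ bad if $(t,\xi)$ is bad for some $\xi$. By (S1), all the sets and maps below have complexity at most $D^C$.

Fix the coordinates $t_j$ with $j\neq k$. Let $I$ and $I'$ be the sets of real and imaginary parts of the $t_k$ for which $t$ is bad.

\begin{claim}
The sets $I$ and $I'$ have measure at most $D^C/L$.
\end{claim}

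\begin{proof}
Choose semi-algebraically, for $s\in I$, a bad pair $(t(s),\xi(s))$ with $\mathrm{Re}\,t_k(s)=s$. Outside a finite set this map is differentiable, and $\dot t=\lambda e_k$ with $|\lambda|\geq1$. Put $v=\dot\xi/\lambda$. Since the pair is bad, we can choose semi-algebraically a point $\zeta(s)\in V$ at which no $u$ satisfies \eqref{vel} for this $v$.

Outside a finite set, $u=\dot\zeta/\lambda$ is defined and belongs to $T_{\zeta(s)}V$. The functions $\gamma_a(s)=G_a(t(s),\xi(s),\zeta(s))$ satisfy $\dot\gamma_a=\lambda\,dG_a(e_k,v,u)$. The failure of \eqref{vel} therefore gives $|\dot\gamma_a|>L|\gamma_a|$ for some $a$. The real or the imaginary part of $\gamma_a$ satisfies the same inequality. We conclude by Lemma \ref{logd}, applied to these $2D$ functions. The argument for $I'$ is the same.
\end{proof}

\noindent Let $\Gamma_k$ be the set of $t$ such that $\mathrm{Re}\,t_k\in\partial I$ and $\mathrm{Im}\,t_k\in\partial I'$, where $I,I'$ are attached to the remaining coordinates of $t$. It meets every complex line parallel to $e_k$ in a finite set, so its real dimension is at most $2n-2$. By the claim, every bad $t$ is within $2D^C/L$ of $\Gamma_k$. We take $\Gamma=\bigcup_k\Gamma_k$ and enlarge $C$. \qed

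\subsection{The exceptional set}\label{exc}
Let $X$ be as in Theorem \ref{main}, endowed with a Hermitian metric. We choose an affine open set $X^\circ$ and non-zero regular functions $w_1,\dots,w_N$ on it such that:
\begin{enumerate}
\item[(i)] they embed $X^\circ$ as a closed subvariety of $\CC^N$, and $\psi=(w_1,\dots,w_n)$ is \'etale;
\item[(ii)] near each point of $X$, some $n$ of them are holomorphic and form a coordinate system.
\end{enumerate}
By (ii) and compactness, tangent vectors to $X^\circ$ satisfy
\begin{equation}\label{norm}
\|u\|\leq C\sum_i\frac{|dw_i(u)|}{1+|w_i|^2}.
\end{equation}

Since $K_X$ is big, there are $\ell\geq1$ and a non-zero $\Omega\in H^0(X,\ell K_X)$ such that all the $w_i\Omega$ are holomorphic on $X$. On $X^\circ$ we have $\Omega=\Phi(w)(dw_1\wedge\dots\wedge dw_n)^{\ell}$ for a polynomial $\Phi$. Thus, for all $i$ and all tangent vectors $u_1,\dots,u_n$ at a point of $X^\circ$,
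\begin{equation}\label{big}
(1+|w_i|)\,|\Phi(w)|\,\big|\det\big(dw_j(u_k)\big)_{j,k\leq n}\big|^\ell\leq C\prod_k\|u_k\|^\ell.
\end{equation}
This is the only use of the general type hypothesis in the proof of Theorem \ref{main}. Let $E_0$ be the union of $X\setminus X^\circ$ and the zero set of $\Phi\,w_1\cdots w_N$.
\smallskip

\noindent $\bullet$ \emph{Parameters.} Let $f$ be differentially algebraic, with $f(0)\notin E_0$. One of $w_1,\dots,w_n$ is non-constant along $f$. Renumber so that it is $x:=w_1$, and write $y_i=w_i$ for $2\leq i\leq n$.

For each $i$, choose an equation \eqref{ode} for $y_i$ of minimal order $k_i$, and then of minimal degree. Its derivative $S_i$ with respect to the last variable is not identically zero along $f$. The \emph{type} of $f$ consists of the renumbering and of the orders and degrees of these equations. There are countably many types, and we fix one.

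Consider the affine space whose coordinates are $x$, the $y_i^{(j)}$ for $j\leq k_i$, the coefficients of the equations, and variables $s_i$ standing for $1/S_i$. Differentiating the equations expresses the derivative of each coordinate with respect to $x$ as a polynomial in the coordinates. This defines a polynomial vector field $\theta$ with rational coefficients, which depends only on the type.

A point $z_*$ where $x'$ and the $S_i$ are finite and non-zero, and the $y_i$ are finite, determines a point $\xi_*$ of this space. A polynomial $Q(x,y_i)$ vanishes along $f$ to order at least $\nu$ at $z_*$ if and only if
\begin{equation}\label{lin}
\theta^jQ(\xi_*)=0,\qquad 0\leq j<\nu.
\end{equation}

\noindent $\bullet$ \emph{Auxiliary polynomials.} For a large integer $A$ we put
\begin{equation}\label{dL}
d=\big\lfloor e^{(\log A)^4}\big\rfloor,\qquad \nu=\lfloor d^2/2\rfloor,\qquad L=e^{\sqrt A}.
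\end{equation}
For $\deg Q\leq d$, the system \eqref{lin} has more unknowns than equations. The entries of its matrix are polynomials in $\xi_*$ of degree $O(d^2)$.

Let $j$ be the least index such that the first $j$ columns are linearly dependent. The cofactors of the last row of their Gram matrix give a non-zero solution. These cofactors are polynomials of degree $O(d^4)$ in $\xi=(\xi_*,\ol\xi_*)$, whose two halves we now regard as independent complex variables. We obtain polynomials $Q_{i,j}(\xi;x,y_i)$, with $j\leq d^2$, which depend only on $A$ and on the type. At the point $\xi$ attached to $(f,z_*)$, for each $i$, one of the $Q_{i,j}$ is non-zero and satisfies \eqref{lin}.
\smallskip

\noindent $\bullet$ \emph{The set $E$.} We apply Theorem \ref{sard} to $V=X^\circ$ and to the polynomials
\begin{equation}\label{list}
w_i\quad(i\leq N),\qquad w_j-t_j\quad(j\leq n),\qquad \partial_x^a\partial_{y_i}^bQ_{i,j}(\xi;x,y_i).
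\end{equation}
Here $D=O(d^4)$. Let $\Gamma_A$ be the resulting set, and let $U_A=\{t:\dist(t,\Gamma_A)\leq D^C/L\}$.

By (S2), the part of $U_A$ in a unit ball is covered by $d^{C}L^{2n-2}$ balls of radius $d^C/L$, for a larger $C$. For every $\eta>0$ and every $C$, the series $\sum_Ad^{C}L^{-\eta}$ converges. Hence the set of points lying in infinitely many $U_A$ has Hausdorff dimension at most $2n-2$.

Let $E$ be the union of $E_0$ and the inverse images of these sets under $\psi$, over all types. Then $\dim_HE\leq2n-2$. Since we can translate the variable $z$, Theorem \ref{main} is a consequence of the next statement.

\begin{thm}\label{center}
Every differentially algebraic entire curve $f$ satisfies $f(0)\in E$.
\end{thm}

\section{Proof of the main result: the analytic part}

\noindent Assume that $f(0)\notin E$. Fix $c_0>0$ such that $f(\ol\D_{c_0})$ avoids $E_0$, and a point $z_*$ as above with $|z_*|<c_0/4$. Fix also
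$$\ep=\frac1{N(8\ell+4)}.$$
We study $f_R(z)=f(Rz)$ for large $R$. From now on $w_i,x,y_i$ denote the pull-backs of these functions by $f_R$, and a prime denotes $d/dz$. The functions $|w_i|^{\pm1}$ are bounded on $\D_{c_0/R}$. The positive constants $c,C$ may depend on $f$, but not on $R$.

\subsection{Removing close zeros and poles}
The curve may contain bubbles at scales too small for the auxiliary polynomials to detect. They appear as zeros and poles of the $w_i$ lying very close to each other. We first discard them.

For each $i$, list the zeros and poles of $w_i$ in $\ol\D_3$ with multiplicity. Match a zero and a pole at minimal distance, remove them, and repeat. If a matched pair is at distance $e^{-\lambda}$, both points are given the \emph{depth} $\lambda$. Unmatched points have depth $-\infty$. By construction,
\begin{equation}\label{sep}
\text{a zero and a pole of $w_i$ of depths $\leq\lambda$ are at distance $\geq e^{-\lambda}$.}
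\end{equation}
We introduce the truncated characteristic
$$\cT(\rho,\lambda)=\sum_i\Big(\mathfrak m(\rho,w_i)+\sum_b\log^+\frac\rho{|b|}\Big),$$
where $b$ runs over the poles of $w_i$ of depth at most $\lambda$.

\begin{lemme}\label{select}
For large $R$ there are $r\in[1,3/2]$, $m\geq\sqrt{\log R}$ and $\Lambda\geq1$, with $\log\Lambda\leq(\log m)^3$, such that the following hold for $\Lambda'=\Lambda m^{11}$.
\begin{enumerate}
\item[(a)] $\cT(\rho,\lambda)\leq(1+\ep)m\sqrt{\lambda/\Lambda'}$ for all $1\leq\rho\leq r+4/m$ and $\lambda\geq\Lambda'$.
\item[(b)] Either $m=\sqrt{\log R}$, or $\cT(r,\Lambda)\geq m-1$.
\end{enumerate}
\end{lemme}

\begin{proof}
To a pair $(r,\Lambda)$ attach the maximum $m$ of $\sqrt{\log R}$ and $\sup_{1\leq\rho\leq r}\cT(\rho,\Lambda)$. Start with $(1,1)$. If (a) fails for some $\lambda=e^s\Lambda'$, replace $(r,\Lambda)$ by $(r+4/m,\lambda)$.

In this step $\log m$ increases by at least $\log(1+\ep)+s/2$, while $\log\Lambda$ increases by $11\log m+s$. So the inequality $\log\Lambda\leq(\log m)^3$ is preserved when $R$ is large. The increments of $r$ have sum $O(1/\sqrt{\log R})$, so $r\leq3/2$ throughout. For fixed $R$ the number $m$ is bounded, hence the process stops and (a) holds. Finally we decrease $r$, keeping $m$ fixed, to obtain (b).
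\end{proof}

\noindent Call \emph{deep} the poles $b_j\in\D_{r+3/m}$ of depth $\lambda_j>\Lambda'$, and let $a_j$ be the zeros matched with them. By (a), for $\lambda\geq\Lambda'$ there are at most $Cm^2\sqrt{\lambda/\Lambda'}$ poles of depth at most $\lambda$ in $\D_{r+3/m}$. A dyadic summation gives
\begin{equation}\label{sparse}
\sum_j\frac1{\lambda_j}\leq\frac{Cm^2}{\Lambda'},\qquad\sum_je^{-\lambda_j/4}\leq e^{-\Lambda'/5}.
\end{equation}
Let $\Pi_i$ be the product of the factors $(z-a_j)/(z-b_j)$ over the deep poles of $w_i$, and put
$$\wt w_i=w_i/\Pi_i.$$
Let $\Delta_j$ be the open disc of center $b_j$ and radius $e^{-\lambda_j/4}$. These discs avoid $\D_{c_0/2R}$. Outside them, \eqref{sparse} gives
\begin{equation}\label{Pi}
|\Pi_i-1|+|\Pi_i'|\leq e^{-\Lambda'/5}.
\end{equation}

On a circle of radius between $1$ and $2$, the mean of $\big|\log|(z-a_j)/(z-b_j)|\big|$ is $O(\lambda_je^{-\lambda_j})$. Therefore
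\begin{equation}\label{Tcomp}
\Big|\sum_iT(\rho,\wt w_i)-\cT(\rho,\Lambda')\Big|\leq1,\qquad 1\leq\rho\leq r+3/m.
\end{equation}
By \eqref{Pi}, the spherical area of $\wt x$ on $\D_{c_0/2R}$ is at least $c$. The Ahlfors--Shimizu formula then gives $T(1,\wt x)\geq c\log R-C$. Together with (a), this shows that
\begin{equation}\label{logR}
\log R\leq Cm.
\end{equation}
So the second alternative holds in (b). By \eqref{Tcomp}, some index $\star$ satisfies
\begin{equation}\label{star}
T(r,\wt w_\star)\geq(m-2)/N.
\end{equation}

Using (N1), write $\wt w_i=p_i/q_i$ on $\D_{r+2/m}$, with $|p_i(0)|,|q_i(0)|\geq e^{-Cm}$. We put
$$r_1=r+m^{-2},\qquad\mu_i=\max(|p_i|,|q_i|),\qquad\sigma=1+\sum_i\frac{|\wt w_i'|}{1+|\wt w_i|^2}.$$
Lemma \ref{PJ} will always be applied with $\rho=r_1$ and $\delta=1/2m$. By (N2),
\begin{equation}\label{taut}
\mathfrak m(\rho,\sigma)\leq C\log m,\qquad1\leq\rho\leq r_1.
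\end{equation}

It remains to control the zeros and poles of \emph{intermediate} depth, namely depth in $(\Lambda m^2,\Lambda']$. Let $\beta$ be the Blaschke product of $\D_{r_1}$ which vanishes at all such points of $\D_{r_1}$, for all $i$, with multiplicity.

\begin{lemme}\label{beta}
We have $\log|\beta(0)|\geq-2\ep m-C$. On $\ol\D_{r+m^{-2}/2}$ we have
$$\mu_i\geq e^{-C\Lambda m^4}|\beta|,\qquad\sigma\leq e^{C\Lambda m^4}|\beta|^{-2}.$$
\end{lemme}

\begin{proof}
The counting function of the intermediate poles at radius $r$ is at most $\cT(r,\Lambda')-\cT(r,\Lambda)\leq\ep m+1$. There are $O(m^2)$ of them in $\D_{r+3/m}$, so passing from $r$ to $r_1$ adds $O(1)$. Each intermediate zero is within $e^{-m^2}$ of its pole, and both have modulus at least $c_0/R\geq e^{-Cm}$. This proves the first inequality.

The zeros of $p_i$ and $q_i$ are the zeros and poles of $w_i$ of depth at most $\Lambda'$. Apply Lemma \ref{PJ} to $p_i$ and $q_i$; each has $O(m^2)$ relevant zeros. Fix $z$. By \eqref{sep}, for at least one of the two functions, all the zeros of depth at most $\Lambda m^2$ are at distance at least $\frac12e^{-\Lambda m^2}$ from $z$. The product of the distances from $z$ to its intermediate zeros is at least $m^{-Cm^2}|\beta(z)|$. This gives the bound for $\mu_i$. The bound for $\sigma$ follows, since $|p_i'q_i-p_iq_i'|\leq Cm$.
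\end{proof}

\subsection{The auxiliary polynomials along the curve}
Let $A=\lceil m\rceil$, and let $d,\nu,L$ be as in \eqref{dL}. We use three more scales,
$$M=\Lambda m^5,\qquad H=\exp(\Lambda m^8),\qquad\tau=\exp(-\Lambda m^9).$$
For every fixed $C$ and large $R$, we have
$$\Lambda m^C\leq d,\qquad d^C\leq L\leq e^{m},\qquad\tau H^C\leq\tau^{1/2},\qquad e^{-\Lambda'/5}H^C\leq\tau^2.$$

Since $f(0)\notin E$, the point $t=\psi(f(0))$ is outside $U_A$ for large $R$. Let $\xi$ be the parameter attached to $(f,z_*)$. For each $i$ choose a non-zero $Q_i=Q_{i,j}(\xi;\cdot)$ satisfying \eqref{lin}.

For $2\leq k\leq n$, let $v_k$ be the vector given by Theorem \ref{sard}, and let $\dot Q_{ik}$ be the derivative of $Q_{i,j}$ with respect to $\xi$ in the direction $v_k$. Multiply $Q_i$ and the $\dot Q_{ik}$ by a common constant, so that the moduli of the coefficients of $Q_i$ have sum $1$.

On polynomials of degree at most $d$ in two variables $h=(h_1,h_2)$ we use the $\ell^2$ norm of the coefficients. The derivatives $\partial_1,\partial_2$ then have norm at most $d$. Define polynomial-valued meromorphic functions of $z$ by
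$$P_i=Q_i(\wt x+\tau h_1,\wt y_i+\tau h_2),\qquad\dot P_{ik}=\dot Q_{ik}(\wt x+\tau h_1,\wt y_i+\tau h_2).$$
Undoing the substitution shows that, for all complex numbers $x_0,y_0$,
\begin{equation}\label{low}
\|Q_i(x_0+\tau h_1,y_0+\tau h_2)\|\geq\frac1{d+1}\Big(\frac\tau{1+|x_0|+|y_0|}\Big)^d.
\end{equation}

\begin{claim}\label{good}
There is a finite family of open discs, whose radii have sum at most $e^{-M/2}$, such that on their complement $\cG$ in $\ol\D_{r_1}$ we have
\begin{enumerate}
\item[(1)] $|q_i|\geq H^{-1}$, and $|\wt w_i|$, $|\wt w_i'|$, $|\wt x'|^{-1}$ are at most $H^3$;
\item[(2)] $|w_i-\wt w_i|+|w_i'-\wt w_i'|\leq\tau^2$;
\item[(3)] $\|P_i'\|\leq H\|P_i\|$;
\item[(4)] $|Q_i(x,y_i)|\leq e^{-cd^2/m}$.
\end{enumerate}
\end{claim}

\begin{proof}
The function $W=p_1'q_1-p_1q_1'=q_1^2\,\wt x'$ is $O(m)$ on $\D_{r+3/2m}$. It has modulus at least $e^{-Cm}$ at $z_*/R$, by Harnack's inequality for $\log|q_1|$ on $\D_{c_0/R}$. Remove the discs of radius $e^{-M}$ centered at the zeros of the $q_i$ and of $W$ in $\D_{r_1+1/2m}$. Lemma \ref{PJ} gives $|q_i|,|W|\geq e^{-CMm^2}$, whence (1). Remove also the $\Delta_j$. Then \eqref{Pi} gives (2).

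The vector-valued function $2^{-d}(q_1q_i)^dP_i$ is holomorphic, of norm at most $1$. By \eqref{low}, its norm at $0$ is at least $e^{-d^2}$. Choose an orthonormal basis in which all its coordinates at $0$ are equal. Apply Lemma \ref{PJ} to each coordinate, and remove the discs of radius $e^{-M}$ centered at the resulting zeros. There are at most $d^C$ of these discs. The logarithmic derivatives of the coordinates and of $q_1q_i$ are now at most $d^Ce^M$, which gives (3).

For (4), consider the potential
$$U(z)=\sum_j\frac{m^2}{\lambda_j}\log\frac{10}{|z-b_j|},$$
which is non-negative on $\D_2$. By \eqref{sparse} and (N3), after removing finitely many discs of total radius at most $6e^{-M}$, we have $U\leq Cm^4M/\Lambda'=Cm^{-2}$. This completes the definition of $\cG$.

The function $\varphi=Q_i(x,y_i)(q_1q_i)^d$ is holomorphic and bounded by $2^d$ on $\D_{r+2/m}\setminus\bigcup\ol\Delta_j$. It vanishes to order at least $\nu$ at $z_*/R$. Let $g\geq0$ be the Green function of $\D_{r+2/m}$ with pole at this point. Then $\log|\varphi|+\nu(g-U)$ is subharmonic on the perforated disc.

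On the outer circle $g=0$. On $\partial\Delta_j$ we have $g\leq Cm\leq m^2/4\leq U$, by \eqref{logR}. The maximum principle gives
$$\log|\varphi|\leq d\log2-\nu(g-U).$$
On $\cG$ we have $g\geq c/m$, $U\leq Cm^{-2}$ and $|q_1q_i|\geq H^{-2}$. This proves (4).
\end{proof}

\subsection{Almost holomorphic normal fields}
Let $z\in\cG$. All the $w_i(z)$ are finite, so $f_R(z)\in X^\circ$. For $2\leq k\leq n$, let $u_k=u_k(z)$ be a tangent vector at $f_R(z)$ given by Theorem \ref{sard}. No regularity in $z$ is required. The first two groups of polynomials in \eqref{list}, together with \eqref{norm}, give
\begin{equation}\label{u}
\|u_k\|\leq CL,\qquad|dw_i(u_k)|\leq L|w_i|,\qquad|dw_j(u_k)-\delta_{jk}|\leq L|w_j(z)-w_j(0)|
\end{equation}
for $i\leq N$ and $j\leq n$. The normal components of $u_k$ are
$$\eta_{ik}=dy_i(u_k)-\frac{y_i'}{x'}\,dx(u_k),\qquad2\leq i,k\leq n.$$
They are bounded by $H^C$. We now show that they are very close to holomorphic functions.

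\begin{lemme}\label{hol}
The functions
$$\alpha_{ik}=-\tau\,\frac{\langle\dot P_{ik},\partial_2P_i\rangle}{\|\partial_2P_i\|^2}$$
are smooth near $\cG$, and on $\cG$ we have $|\alpha_{ik}-\eta_{ik}|+|\dbar\alpha_{ik}|\leq\tau H^C$.
\end{lemme}

\begin{proof}
We fix $z\in\cG$ and drop the indices. Let $P^0$ and $\dot P^0$ be defined like $P$ and $\dot P$, with $(x,y)$ in place of $(\wt x,\wt y)$. By \eqref{low} and Claim \ref{good}(4), the constant term of $P^0$ has modulus at most $\frac12\|P^0\|$. Hence
$$\|\partial_1P^0\|+\|\partial_2P^0\|\geq\tfrac12\|P^0\|.$$
The coefficients of $P^0$ are constant multiples of the last group of polynomials in \eqref{list}. So \eqref{vel}, applied to each coefficient, gives
$$\big\|\tau\dot P^0+dx(u)\,\partial_1P^0+dy(u)\,\partial_2P^0\big\|\leq\tau L\|P^0\|.$$
By Claim \ref{good}(2), we pass from $P^0,\dot P^0$ to $P,\dot P$ by translating each $h_j$ by at most $\tau$. This operator commutes with $\partial_1,\partial_2$, and both it and its inverse have norm at most $e^{2d\tau}\leq2$. Therefore
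\begin{gather}
\|\partial_1P\|+\|\partial_2P\|\geq\tfrac18\|P\|,\label{grad}\\
\big\|\tau\dot P+dx(u)\,\partial_1P+dy(u)\,\partial_2P\big\|\leq4\tau L\|P\|.\label{move}
\end{gather}

By the chain rule, $\tau P'=\wt x'\partial_1P+\wt y'\partial_2P$. Parts (1)--(3) of Claim \ref{good} then give
$$\Big\|\partial_1P+\frac{y'}{x'}\,\partial_2P\Big\|\leq\tau H^C\|P\|.$$
With \eqref{grad} this shows that $0<\|P\|\leq H^C\|\partial_2P\|$, so $\alpha$ is smooth near $z$. With \eqref{move} it shows that
$$\|\tau\dot P+\eta\,\partial_2P\|\leq\tau H^C\|\partial_2P\|.$$
The number $\alpha$ minimizes the left-hand side as a function of $\eta$. Hence $\alpha$ satisfies the same inequality, and $|\alpha-\eta|\leq\tau H^C$.

Finally, $P$ and $\dot P$ are holomorphic in $z$, so
$$\frac{\partial\alpha}{\partial\bar z}=-\frac{\langle\tau\dot P+\alpha\,\partial_2P,\ \partial_2P'\rangle}{\|\partial_2P\|^2}.$$
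Since $\|\partial_2P'\|\leq dH\|P\|\leq H^C\|\partial_2P\|$, the lemma follows.
\end{proof}

\subsection{End of the proof of Theorem \ref{center}}
We define on $\cG$
$$\Sigma=\Phi(\wt w)\big(\wt x'\det(\alpha_{ik})\big)^\ell,\qquad S=\beta^{2\ell+1}\,\Sigma/q_\star.$$
The determinant of $f_R',u_2,\dots,u_n$ in the coordinates $\psi$ equals $x'\det(\eta_{ik})$, and $\|f_R'\|\leq C\sigma$ by \eqref{norm}. So \eqref{big}, \eqref{u} and Lemma \ref{hol} give
$$(1+|\wt w_\star|)\,|\Sigma|\leq CL^{n\ell}\sigma^\ell.$$
It follows that on $\cG$
\begin{equation}\label{S}
|S|\leq CL^{n\ell}\,|\beta|^{2\ell+1}\frac{\sigma^\ell}{\mu_\star},\qquad|\dbar S|\leq\tau H^C.
\end{equation}

\noindent $\bullet$ \emph{The upper bound.} Choose $\rho\in[r,r+m^{-2}/2]$ such that $\partial\D_\rho$ avoids the closures of the removed discs. By \eqref{S} and Lemma \ref{beta},
$$|S|\leq e^{C\Lambda m^4}\qquad\text{on }\cG\cap\ol\D_\rho.$$
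Let $\Theta$ be the outer function on $\D_\rho$ whose boundary modulus is $\mu_\star\sigma^{-\ell}$. It is continuous up to the boundary and satisfies $|\Theta|\leq1$. On $\partial\D_\rho$ we have $|S\Theta|\leq CL^{n\ell}$.

Let $c_j$ and $\rho_j$ be the centers and radii of the removed discs. The integral of $\sum\rho_j/|z-c_j|$ over $\D_1$ is $O(e^{-M/2})$, and the doubled discs have total area $O(e^{-M})$. The annulus $1\leq RL^2|z|\leq2$ has area at least $e^{-Cm}$, by \eqref{logR}. So it contains a point $b$, outside the doubled discs, with
$$\sum_j\frac{\rho_j}{|b-c_j|}\leq e^{-M/3}.$$
Apply the Cauchy--Pompeiu formula to $S\Theta$ on $\cG\cap\D_\rho$, at the point $b$. Since $M=\Lambda m^5$, we get
\begin{equation}\label{up}
|S\Theta(b)|\leq CL^{n\ell}+Ce^{C\Lambda m^4-M/3}+C\tau H^C\leq CL^{n\ell}.
\end{equation}

\noindent $\bullet$ \emph{The lower bound.} The point $Rb$ has modulus comparable to $L^{-2}$. Taylor's formula for the fixed map $f$ at the origin gives
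$$|w_j(b)-w_j(0)|\leq CL^{-2},\qquad|y_i'(b)|\leq CR,$$
$$|x(b)-x(0)|\leq C|b|\,|x'(b)|,\qquad|x'(b)|\geq L^{-C}.$$
The last inequality in \eqref{u} then gives $\eta_{ik}(b)=\delta_{ik}+O(1/L)$. Moreover $|\Phi(w(b))|\geq c$. Hence
$$|\Sigma(b)|\geq L^{-C}.$$

The functions $-\log|\beta|$, $-\log|q_\star|$ and $-\log|\Theta|$ are non-negative and harmonic on $\D_{c_0/R}$, and they are $O(m)$ at the origin. By Harnack's inequality, their values at $b$ and at $0$ differ by $O(1)$. By (N1), \eqref{taut} and \eqref{star},
$$\log|\Theta(0)|-\log|q_\star(0)|\geq T(\rho,\wt w_\star)-C\log m\geq\frac mN-C\log m.$$
Using Lemma \ref{beta} and the choice of $\ep$, we obtain
$$\log|S\Theta(b)|\geq\frac mN-(4\ell+2)\ep m-C\log L\geq\frac m{2N}-C\sqrt m.$$
On the other hand, \eqref{up} gives $\log|S\Theta(b)|\leq C\sqrt m$. Since $m\to\infty$ with $R$, this is a contradiction. Theorem \ref{center} is proved, and with it Theorems \ref{main} and \ref{surf}. \qed

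\section{Comments on the full conjecture and further results}

\begin{proof}[Proof of Corollary \ref{dich}]
One implication is Theorem \ref{surf}. If $X$ is not of general type, we use the Enriques--Kodaira classification. Either $X$ is birational to an abelian surface, or it is ruled, or it has a dominant family of curves of geometric genus one; for K3 surfaces this is \cite{MM}. In each case the entire curves cover a set of full measure.
\end{proof}

\noindent Theorem \ref{main} also applies to foliations in any dimension.

\begin{cor}\label{fol}
Let $X$ be a projective manifold of general type and dimension $n\geq2$. There is a set $E\subset X$ of Hausdorff dimension at most $2n-2$ with the following property. If $\mathcal F$ is any singular holomorphic foliation by curves on $X$, then $E$ contains every entire curve which is tangent to $\mathcal F$ and not contained in its singular set.
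\end{cor}

\begin{proof}
Let $Y$ be the Zariski closure of such a curve. Along the curve, the derivative $dy/dx$ of a rational function is again the restriction of a rational function on $Y$. So $\CC(Y)$ is stable under $d/dx$. As this field has finite transcendence degree, the curve is differentially algebraic.
\end{proof}

\begin{remark}{\rm
For $n=2$, McQuillan \cite{McQ} proves the stronger statement that these curves are algebraic. For a single foliation in any dimension, Brunella \cite{Bru} shows that the parabolic leaves form a pluripolar set as soon as one leaf is hyperbolic. This does not give Theorem \ref{surf}. An equation of higher order defines a foliation on a variety of dimension possibly larger than two, and a pluripolar subset of that variety can project onto $X$. Theorem \ref{sard} avoids the difficulty because it treats all the parameters $\xi$ above a given point at once.}
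\end{remark}

\noindent Two steps separate these results from the conjecture. First, the sets $\Gamma_A$ have unbounded complexity, so their upper limit need not be algebraic. Second, in dimension at least three a single jet differential does not force \eqref{ode}. The approximating curves may then depend on an unbounded number of parameters, and Theorem \ref{sard} no longer applies.

We also use that \eqref{ode} holds exactly. On a large disc, jet differentials are only small. We therefore leave open the following strengthening of Theorem \ref{surf}.

\begin{question}{\rm
On a surface of general type, is the Kobayashi--Royden pseudometric non-degenerate outside a set of Hausdorff dimension at most two?}
\end{question}

\end{document}
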